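\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Kb{\overline{K}}
\def\hh{\widehat{h}}
\def\p{\mathfrak{p}}
\def\a{\alpha}
\def\s{\sigma}
\def\l{\lambda}
\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}

\begin{document}

\title[Lehmer's problem for Drinfeld modules]{Lehmer's problem for Drinfeld modules, supersingular reduction and Herbrand functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Denis conjectured that the canonical height of a non-torsion point of degree $D$ of a Drinfeld module is at least $c/D$. We prove this for all Drinfeld modules of rank two and finite characteristic over a global function field, and for those of any rank and finite characteristic that have a supersingular place. In generic characteristic we show that one supersingular place gives the bound $cD^{-1}\exp(-C\sqrt{\log 2D})$. This yields the conjectured exponent for a set of density one of rank two modules over $\F_q(T)$.
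\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this article is to bound from below the canonical height on a Drinfeld module without assuming complex multiplication.

Let $A$ be the ring of functions regular outside one closed point of a smooth projective curve over $\F_q$. Let $\phi$ be a Drinfeld $A$-module over a global function field $K$, and $\hh$ its canonical height. The analogue of Lehmer's conjecture, stated by Denis \cite{Denis} (see \cite{Ghioca} for modules of finite characteristic), asserts that there is a constant $c>0$ such that
$$
\hh(\a)\geq \frac{c}{[K(\a):K]}
$$
for every non-torsion point $\a\in\Kb$. The exponent of the degree cannot be improved, as one sees by taking the division points of a fixed non-torsion point. We prove the following.

\medskip\noindent
{\bf Theorem A.} {\it The conjecture holds for every Drinfeld module of rank two and finite characteristic over $K$.}

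\medskip\noindent
{\bf Theorem B.} {\it Let $\phi$ have any rank. Assume that $\phi$ has potentially good supersingular reduction at one place, and let $\p\subset A$ be the characteristic of this reduction. Let $L$ be the extension of $K$ generated by $\overline{\F}_q$ and the torsion points of order prime to $\p$. There are constants $c,C>0$ such that for every non-torsion $\a\in \Kb$, with $D=[L(\a):L]$,
\begin{itemize}
\item $\hh(\a)\geq c/D$ if $\phi$ has finite characteristic,
\item $\hh(\a)\geq c\,D^{-1}\exp\big(-C\sqrt{\log 2D}\,\big)$ if $\phi$ has generic characteristic.
\end{itemize}
A fortiori these bounds hold with $D=[K(\a):K]$.}

\medskip
The hypothesis of Theorem B holds for a set of density one of rank two modules over $\F_q(T)$ (Corollary \ref{density}). We do not obtain the whole conjecture. In generic characteristic a factor $D^{o(1)}$ remains, and modules without any supersingular place, which exist by \cite{Poonen}, are not covered by Theorem B.

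Here is how the proof goes for $\phi_T=f=TX+TX^q+X^{q^2}$ over $K=\F_q(T)$, when $\a$ is separable of degree $D$ and integral at $T$.
\begin{itemize}
\item Modulo $T$ the polynomial $f$ is a power of Frobenius. So $T^D$ divides the resultant of the characteristic polynomials of $\a$ and $f^l(\a)$, for $l\geq 1$.
\item The polynomial $f$ contracts each residue disc. If it identifies no conjugates, the resultant attached to $f^j(\a)$ and $f^l(\a)$, for $j<l$, is divisible by $T^{jD}$. This is true however ramified $\a$ may be, because the contraction is governed by a concave function.
\item Hence the iterates $f^j(\a)$ with $k<j\leq 2k$ contribute about $k^2$ per point to a discriminant. When $\hh(\a)$ is small the other places allow only $O(\log D)$ per point. We take $k$ of size $\sqrt{\log D}$.
\item If conjugates are identified late in the orbit, an earlier point of the orbit is highly ramified at $T$. Its discriminant alone then gives the bound.
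\end{itemize}
The term $\log D$ comes from the places at infinity. In finite characteristic there are none, and nothing is lost.

\medskip
The parts of the article are as follows.
\begin{itemize}
\item Section 1 bounds from below the valuations of the resultants along an orbit, for any additive polynomial that lifts a power of Frobenius at one place.
\item Section 2 shows that collisions between conjugates force ramification, and that ramification makes discriminants divisible.
\item Section 3 combines these estimates with the product formula.
\item Section 4 applies the result to Drinfeld modules and proves Theorems A and B.
\item Appendix A contains the estimates needed at the places of bad reduction.
\end{itemize}

Bounds with the conjectured exponent, up to logarithms, were obtained by Denis \cite{Denis} for the Carlitz module, by Bosser and Galateau \cite{BG} for modules with complex multiplication, and by Demangos \cite{Demangos} under an assumption that provides many supersingular primes. For general modules \cite{BG} gives a bound polynomial in $1/D$. In finite characteristic Ghioca \cite{Ghioca} proved such a bound by a local method, and showed that the local form of the conjecture is false.

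The closest work is that of Mello \cite{Mello}, who obtained the exponent one for an elliptic curve over a number field from a single supersingular prime. Playing a Frobenius congruence against a Vandermonde determinant is the method of Dobrowolski \cite{Dob}, in the form given by Cantor and Straus \cite{CS}. Congruences coming from inertia were used by Amoroso and Dvornicich \cite{AD}, and the centrality of Frobenius at a supersingular prime by Habegger \cite{Hab}. The first inequality of the appendix is due to Baker \cite{Baker}.

\section{The valuation of the resultants along an orbit}

\subsection{Notation}\label{notation}

Let $K$ be a global function field of characteristic $p$. We identify a place $u$ of $K$ with the valuation such that $u(K^\times)=\Z$, and write $\deg u$ for the degree of its residue field over $\F_p$. The letter $w$ denotes an extension of some $u$ to $\Kb$.

Suppose that $\Phi(w)$ depends only on the restriction of $w$ to a finite normal extension of $K$. We write $\E_u\Phi$ for its mean over the places of that extension above $u$. The product formula and the Weil height then read
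$$
\sum_u \deg u\cdot \E_u\, w(x)=0\quad (x\neq 0),\qquad h(x)=\sum_u\deg u\cdot\E_u\max(0,-w(x)).
$$

In Sections 1 to 3 we fix the following data.
\begin{itemize}
\item A place $v$ of $K$, with uniformizer $\pi$ and residue field $k_v$.
\item An additive polynomial $f\in K[X]$ with $v$-integral coefficients, whose degree $Q>1$ is a power of $|k_v|$, and such that
$$
f\equiv X^Q \pmod \pi .
$$
\item A Galois extension $L|K$ unramified at $v$, possibly infinite, and an element $\s\in\Gal(L|K)$ that fixes every place of $L$ above $v$ and induces $x\mapsto x^Q$ on its residue field. We extend $\s$ to $\Kb$. One may always take $L=K$ and $\s=1$.
\end{itemize}

We write $f^n$ for the $n$-th iterate of $f$, and put
$$
\hh(x)=\lim_n Q^{-n}h(f^n(x)),\qquad \l_w(x)=\lim_n Q^{-n}\max(0,-w(f^n(x))).
$$
Call a place $u$ \emph{good} if $f$ has $u$-integral coefficients and its leading coefficient is a unit at $u$. Almost all places are good, including $v$. We use the standard properties of canonical heights \cite{CaSi}:
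$$
\l_w\circ f=Q\l_w,\qquad \hh=\sum_u\deg u\cdot\E_u\l_w,\qquad |\l_w(x)-\max(0,-w(x))|\leq C_u ,
$$
where $C_u$ depends only on $f$ and $u$, and is zero when $u$ is good. The height $\hh$ is invariant under $\Aut(\Kb|K)$.

\subsection{The contraction of the residue discs}

\begin{defi}
For $s\geq 0$ put $\eta(s)=\min(Qs,s+1)$, and let $\eta^n$ be the $n$-th iterate of $\eta$.
\end{defi}

This function is a lower bound for the Newton copolygon of $f$, that is, for the inverse of its Herbrand function. For these functions and their behaviour under composition see \cite{Lubin} and \cite[Appendix B]{Fargues}. We need only the following lemma.

\begin{lemm}\label{eta}
Let $n\geq 0$.
\begin{enumerate}
\item If $w|v$ and $w(x)\geq 0$, then $w(f^n(x))\geq \eta^n(w(x))$.
\item The function $\eta^n$ is increasing, and $\eta^n(s+t)\leq \eta^n(s)+\eta^n(t)$.
\item For $s>0$ we have $\eta^n(s)\geq \min(Q^ns,1)$ and $\eta^n(s)\geq\log_Q(Q^ns)$.
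\end{enumerate}
\end{lemm}
\begin{proof}
We can write $f=X^Q+\pi Xg(X)$ with $g$ integral at $v$, which gives (1). The function $\eta$ is increasing and concave and vanishes at $0$. The same is then true of $\eta^n$, which gives (2).

The first inequality of (3) follows by induction from $\eta(s)\geq\min(Qs,1)$. For the second, note that $s\geq \log_Q s$, which settles $n=0$. If $s\geq 1/(Q-1)$, then $\eta^n(s)=s+n\geq \log_Q(Q^ns)$. Otherwise $\eta^n(s)=\eta^{n-1}(Qs)$, and we conclude by induction.
\end{proof}

\subsection{The conjugates of the iterates}

Fix $\a\in\Kb$ with $\hh(\a)>0$. Let $P$ be its monic minimal polynomial over $L$. Write $D=\deg P=dd'$, where $d$ is the separable degree and $d'$ the inseparable degree. Let $S_0$ be the set of the $d$ roots of $P$, and put
$$
S_n=f^n(S_0),\qquad Z_n=\s^{-n}(S_n).
$$
The group $\Aut(\Kb|L)$ acts transitively on $S_0$ and commutes with $f$. Hence all the fibres of $f^n:S_0\to S_n$ have the same cardinality $\mu_n$. The height $\hh$ equals $Q^n\hh(\a)$ on $S_n$ and on $Z_n$, so the sets $Z_n$ are pairwise disjoint.

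\begin{defi}
We put $b_n=Q^n/\mu_n$.
\end{defi}

Since $\mu_n\leq\mu_{n+1}\leq Q\mu_n$ and $\mu_n\leq d$, we have
\begin{equation}\label{bn}
b_0=1,\qquad b_n\leq b_{n+1}\leq Qb_n,\qquad b_n\to\infty .
\end{equation}
This sequence measures the growth of the total height:
\begin{equation}\label{total}
\sum_{x\in S_n}\hh(x)=\sum_{x\in Z_n}\hh(x)=b_n\,d\,\hh(\a).
\end{equation}

Call a valuation $w|v$ \emph{integral} if the coefficients of $P$ are $w$-integral. The coefficients of every $\s^{-n}P$ are then $w$-integral too, because $\s$ fixes the restriction of $w$ to $L$. So are all the elements of the sets $S_n$ and $Z_n$.

\begin{lemm}\label{integral}
The proportion of the $w|v$ that are not integral is at most $D\hh(\a)$.
\end{lemm}
\begin{proof}
Since $w(L^\times)=\Z$, for such a $w$ some coefficient of $P$ has valuation at most $-1$. By Gauss's lemma $d'\sum_{x\in S_0}\l_w(x)\geq 1$. The left-hand side is nonnegative for every $w|v$, and its mean is at most $D\hh(\a)$.
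\end{proof}

\subsection{The Frobenius congruence}

\begin{prop}\label{resultant}
Let $w|v$ be integral, let $0\leq j<l$, and let $y\in Z_l$. Then
$$
\sum_{x\in Z_j}w(x-y)\;\geq\;\log_Q\frac{b_j}{d'} .
$$
\end{prop}
\begin{proof}
Write $y=f^l(y_0)$, where $y_0$ is a root of $R=\s^{-l}P$. Put $n=l-j$ and $z=f^n(y_0)$. In the valuation ring of $w$ we have $z\equiv y_0^{Q^n}$ modulo $\pi$, and $\s^n(c)\equiv c^{Q^n}$ modulo $\pi$ for every coefficient $c$ of $R$. Therefore
$$
(\s^{-j}P)(z)=(\s^nR)(z)\equiv R(y_0)^{Q^n}=0\pmod\pi .
$$
Each root of $\s^{-j}P$ has multiplicity $d'$, so
$$
\sum_{x_0\in\s^{-j}(S_0)}w(x_0-z)\geq \frac1{d'}.
$$

The fibres of $f^j:\s^{-j}(S_0)\to Z_j$ have $\mu_j$ elements. In the fibre above $x\in Z_j$ choose a point $\tilde x$ for which $w(\tilde x-z)$ is largest. Then $\sum_x w(\tilde x-z)\geq 1/(\mu_jd')$. As $f$ is additive, $x-y=f^j(\tilde x-z)$. The three parts of Lemma \ref{eta} now give
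$$
\sum_{x\in Z_j}w(x-y)\geq\sum_{x\in Z_j}\eta^j\big(w(\tilde x-z)\big)\geq \eta^j\Big(\frac1{\mu_jd'}\Big)\geq \log_Q\frac{b_j}{d'} .\qedhere
$$
\end{proof}

\section{Collisions of conjugates and ramification}

To use many sets $Z_n$ at once we need them to have the same size. This section deals with the orbits for which the sizes keep decreasing. We assume here that $f'(0)\neq 0$, and put $M=v(f'(0))$.

Fix $w|v$. Let $I\subset\Aut(\Kb|K)$ be its inertia group, and $K^{sh}$ the field of the separable elements fixed by $I$. This field contains $L$ and $\overline{\F}_p$, and its value group is $\Z$. In particular $I$ preserves each set $S_n$. Moreover, if $x$ has degree at most $e$ over $K^{sh}$, then
\begin{equation}\label{gap}
w(x)>0\ \Longrightarrow\ w(x)\geq 1/e .
\end{equation}

\begin{defi}
For $x\in\Kb$ we write $e(x)$ for the cardinality of the orbit $Ix$.
\end{defi}

\subsection{A late collision forces ramification}

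\begin{prop}\label{collision}
Let $n\geq m$, and assume that $\mu_{n+1}>\mu_n$. Then for every $y\in S_m$,
$$
e(y)\geq Q^{-M-1}\,\frac{b_n}{b_m}.
$$
\end{prop}
\begin{proof}
Consider the set
$$
\mathcal{T}=\{\,t\;|\;y+t\in S_m,\ \ f^{n+1-m}(t)=0,\ \ f^{n-m}(t)\neq 0\,\}.
$$
It has $(\mu_{n+1}-\mu_n)/\mu_m$ elements. So it is not empty, and $|\mathcal T|\leq Q\mu_n/\mu_m$.

The roots of the iterates of $f$ are separable over $K$ and have positive valuation. The product of the nonzero roots of $f$ has valuation $M$, so each of them has valuation at most $M$. For $t\in\mathcal T$ the element $f^{n-m}(t)$ is such a root. Lemma \ref{eta} gives $M\geq\log_Q(Q^{n-m}w(t))$, that is,
$$
0<w(t)\leq Q^{M-(n-m)} .
$$

The stabilizer of $y$ in $I$ preserves $\mathcal T$. Hence the separable element $\prod_{t\in\mathcal T}t$ has degree at most $e(y)$ over $K^{sh}$. By (\ref{gap}),
$$
\frac1{e(y)}\leq\sum_{t\in\mathcal T}w(t)\leq \frac{Q\mu_n}{\mu_m}\,Q^{M-(n-m)}=Q^{M+1}\,\frac{b_m}{b_n}.\qedhere
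$$
\end{proof}

\subsection{The discriminant of a ramified iterate}

\begin{prop}\label{disc}
Let $w$ be integral and let $y\in S_m$. Let $\Lambda\geq 2$ be such that $e(y)\geq\Lambda$ and $b_m\geq \Lambda d'$. Then
$$
\sum_{y'\in S_m\setminus\{y\}}w(y'-y)\geq \frac\Lambda2 .
$$
\end{prop}
\begin{proof}
Write $y=f^m(x)$ with $x\in S_0$. The map $f^m:Ix\to Iy$ is surjective and its fibres have at most $\mu_m$ elements, so $e(x)\leq\mu_me(y)$. The degree of $x$ over $K^{sh}$ is therefore at most $\mu_me(y)d'$.

Choose $\zeta\in\overline\F_p$ with $w(x-\zeta)>0$. For $\gamma\in I$ we get from (\ref{gap}) that
$$
w(\gamma x-x)\geq w(x-\zeta)\geq\frac1{\mu_me(y)d'} .
$$
Since $\gamma y-y=f^m(\gamma x-x)$, Lemma \ref{eta} gives
$$
w(\gamma y-y)\geq\min\Big(\frac{b_m}{e(y)d'},1\Big)\geq\frac{\Lambda}{e(y)} .
$$
So the $e(y)-1$ points of $Iy\setminus\{y\}$ contribute at least $\Lambda/2$ to the sum. The other terms are nonnegative.
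\end{proof}

\section{The lower bound for the height}

\subsection{The product formula}

Let $c_f$ be the leading coefficient of $f$, and put $\kappa_u=u(c_f)/(Q-1)$.

\begin{defi}
For $w|u$ and $x\neq y$ put $g_w(x,y)=w(x-y)+\l_w(x)+\l_w(y)+\kappa_u$. For a finite set $Y\subset\Kb$ put
$$
G_w(Y)=\sum_{x\neq y}g_w(x,y),
$$
the sum being over the ordered pairs of distinct elements of $Y$.
\end{defi}

If $u$ is good then $g_w\geq 0$, and $g_w(x,y)=w(x-y)$ for $w$-integral $x$ and $y$.

\begin{prop}\label{global}
There is a constant $C_0\geq 1$, depending only on $K$ and $f$, such that for every set $Y\subset\Kb$ with $N\geq1$ elements,
$$
\E_vG_w(Y)\leq 2N\sum_{x\in Y}\hh(x)+
\begin{cases}
C_0N\log 2N&\text{in general,}\\
C_0N&\text{if } f'(0)=0.
\end{cases}
$$
\end{prop}
\begin{proof}
The product formula, applied to $c_f$ and to the differences $x-y$, gives
$$
\sum_u\deg u\cdot\E_uG_w(Y)=2(N-1)\sum_{x\in Y}\hh(x).
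$$
The terms at the good places are nonnegative. At the finitely many other places we apply Proposition \ref{baker}, or Proposition \ref{bakerbis} if $f'(0)=0$. In the second case the terms $2\sum_x\l_w(x)$ that appear add up to at most $2\sum_x\hh(x)$.
\end{proof}

In proving the next two theorems we may assume that $D\hh(\a)\leq 1/2$. By Lemma \ref{integral}, at least half of the $w|v$ are then integral. For the others we use $G_w\geq0$.

\subsection{The case $f'(0)=0$}

\begin{theo}\label{insep}
Assume that $f'(0)=0$. There is a constant $c>0$, depending only on $K$ and $f$, such that $\hh(\a)\geq c/[L(\a):L]$ whenever $\hh(\a)>0$.
\end{theo}
\begin{proof}
Put $k=(Q+1)C_0+1$. Let $j$ be the first index with $b_j\geq Q^kd'$. By (\ref{bn}), $b_j\leq Q^{k+1}d'$.

Take $Y=Z_j\cup Z_{j+1}$ and $s=|Z_{j+1}|$, so that $N\leq (Q+1)s$. By Proposition \ref{resultant} we have $G_w(Y)\geq 2sk$ for integral $w$. Proposition \ref{global} and (\ref{total}) then give
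$$
sk\leq (Q+1)s\,\big(2(b_j+b_{j+1})\,d\,\hh(\a)+C_0\big).
$$
Hence $1\leq 2(Q+1)^2Q^{k+1}D\,\hh(\a)$.
\end{proof}

\subsection{The case $f'(0)\neq0$}

\begin{theo}\label{sep}
Assume that $f'(0)\neq0$. There are constants $c,C>0$, depending only on $K$, $v$ and $f$, such that
$$
\hh(\a)\geq \frac cD\,\exp\big(-C\sqrt{\log 2d}\,\big)
$$
whenever $\hh(\a)>0$. Here $D$ is the degree and $d$ the separable degree of $\a$ over $L$.
\end{theo}
\begin{proof}
Put $\Lambda=2+8C_0\log 2d$. Let $m$ be the first index with $b_m\geq\Lambda d'$, and $m'$ the first index with $b_{m'}\geq Q^{M+1}\Lambda b_m$. By (\ref{bn}),
$$
b_m\leq Q\Lambda d',\qquad d'\leq b_{m'}\leq Q^{M+3}\Lambda^2d' .
$$

\emph{First case: $\mu_{n+1}>\mu_n$ for some $n\geq m'$.} Take $Y=S_m$, so that $N\leq d$. By Proposition \ref{collision} we have $e(y)\geq\Lambda$ for all $y\in Y$ and all $w|v$. By Proposition \ref{disc} we get $G_w(Y)\geq N\Lambda/2$ for integral $w$. Proposition \ref{global} and (\ref{total}) give
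$$
\frac\Lambda4\leq 2b_m\,d\,\hh(\a)+C_0\log 2d\leq 2Q\Lambda D\,\hh(\a)+\frac\Lambda8 .
$$
In this case $D\hh(\a)\geq 1/(16Q)$.

\emph{Second case: $\mu_n$ is constant for $n\geq m'$.} For these $n$ the sets $Z_n$ have the same cardinality $s\leq d$, and $b_n=Q^{n-m'}b_{m'}$. Let $k$ be the smallest positive integer such that
$$
\frac{k(k-1)}2\geq 1+C_0\log 2kd .
$$
Then $k=O(\sqrt{\log 2d})$. Take for $Y$ the union of the sets $Z_j$ with $m'+k<j\leq m'+2k$, so that $N=ks$.

For these $j$ we have $\log_Q(b_j/d')\geq k$. Applying Proposition \ref{resultant} to each pair $j<l$, we get $G_w(Y)\geq k(k-1)\cdot sk$ for integral $w$. By (\ref{total}), the sum of the heights of the points of $Y$ is at most $2Q^{2k}b_{m'}d\,\hh(\a)$. After division by $N$, Proposition \ref{global} gives
$$
\frac{k(k-1)}2\leq 4Q^{2k}b_{m'}\,d\,\hh(\a)+C_0\log 2kd .
$$
Hence $1\leq 4Q^{2k+M+3}\Lambda^2D\,\hh(\a)$, which is a bound of the stated form.
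\end{proof}

\section{Applications to Drinfeld modules}

We regard each $\phi_a$, for $a\in A$, as an additive polynomial, and refer to \cite[Chapter 4]{Goss} for the basic theory. The canonical height of $\phi$ is the canonical height of $\phi_a$ for any nonconstant $a$. It vanishes exactly at the torsion points, by Northcott's theorem.

Passing to a finite extension of $K$ multiplies $\hh$ by a constant and does not increase degrees. Replacing $\phi$ by a $K$-isomorphic module changes nothing. We use both operations freely.

\subsection{Modules with a supersingular place}

Assume that the $\phi_a$, for $a\neq0$, have $v$-integral coefficients and unit leading coefficients. Let $\p$ be the characteristic of the reduction. The reduction is \emph{supersingular} if it has no nonzero $\p$-torsion point over $\overline{k}_v$.

\begin{lemm}\label{lift}
Assume that the reduction is supersingular, and let $L$ be as in Theorem B. There are $a\in\p\setminus\{0\}$ and $\s\in\Gal(L|K)$ such that $v$, $f=\phi_a$, $L$ and $\s$ satisfy the conditions of Section \ref{notation}.
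\end{lemm}
\begin{proof}
Let $a$ generate a positive power of $\p$. The reduction of $\phi_a$ has no nonzero root, so it equals $\xi X^{Q_0}$ with $\xi\in k_v^\times$ and $Q_0=\deg\phi_a$. After replacing $a$ by a power, $Q_0$ is a power of $|k_v|$. Then $\phi_{a^n}$ reduces to $\xi^nX^{Q_0^n}$. Replacing $a$ by $a^{|k_v|-1}$, we obtain $f=\phi_a\equiv X^Q$.

Let $b\in A\setminus\p$. The reduction of $\phi_b$ is separable and has the same degree as $\phi_b$. So the roots of $\phi_b$ generate a Galois extension unramified at $v$, and they have distinct reductions at each $w|v$. Thus $L|K$ is Galois and unramified at $v$.

Let $\s_w$ be the element of the decomposition group of $w$ in $\Gal(L|K)$ that induces $x\mapsto x^Q$ on the residue field. If $t$ is a root of $\phi_b$, then $\s_w(t)$ and $f(t)$ are roots of $\phi_b$ with the same reduction. Hence $\s_w(t)=f(t)$. On $\overline\F_q$ the element $\s_w$ is the $Q$-th power map. Therefore $\s_w$ does not depend on $w$, and we take $\s=\s_w$.
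\end{proof}

\begin{proof}[Proof of Theorem B]
After a finite extension and an isomorphism we may apply Lemma \ref{lift}. The coefficient $f'(0)$ is the image of $a$ in $K$. In finite characteristic, the characteristic of $\phi$ is $\p$, so $f'(0)=0$ and Theorem \ref{insep} applies. In generic characteristic $f'(0)\neq0$, and we apply Theorem \ref{sep} together with $d\leq D$.
\end{proof}

\subsection{Rank two in finite characteristic}

\begin{lemm}\label{ranktwo}
Let $\phi$ have rank two and characteristic $\p\neq0$. After a finite extension and an isomorphism, either $\phi$ has good supersingular reduction at some place, or all its coefficients lie in $\overline\F_q$.
\end{lemm}
\begin{proof}
Let $a$ generate a positive power of $\p$, and put $n=|A/a|$. For a Drinfeld module $\psi$ of characteristic $\p$, the lowest term of $\psi_a$ has degree $n^H$. The integer $H$ is the height of $\psi$. It lies between $1$ and the rank, and equals the rank exactly when $\psi$ is supersingular.

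If $\phi$ has height $2$, every place of good reduction is supersingular. Otherwise, after a finite extension and an isomorphism, the coefficient of $X^n$ in $\phi_a$ is $1$. By \cite[Proposition 7.1]{Drinfeld} we may also assume that $\phi$ has stable reduction everywhere. This means that for each place $u$ there is $\xi\in K^\times$ such that the polynomials $\xi^{-1}\phi_b(\xi X)$ are $u$-integral and reduce to a Drinfeld module of rank $1$ or $2$.

Suppose that none of these reductions is supersingular of rank $2$. Then all of them have height $1$. So the coefficient $\xi^{n-1}$ of $X^n$ in $\xi^{-1}\phi_a(\xi X)$ is a unit at $u$, and $\phi$ itself is $u$-integral. This holds for every $u$, so the coefficients of $\phi$ are constants.
\end{proof}

\begin{proof}[Proof of Theorem A]
In the first case of Lemma \ref{ranktwo} we apply Theorem B. In the second case $\hh=h$, and the elements of $\overline\F_q$ are torsion points. The minimal polynomial over $K$ of a non-torsion point $\a$ therefore has a coefficient with a pole. Gauss's lemma at this pole gives $h(\a)\geq 1/[K(\a):K]$.
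\end{proof}

\subsection{Examples in generic characteristic}

Let $A=\F_q[T]$, let $K$ be a finite extension of $\F_q(T)$, and let
$$
\phi_T=TX+g_1X^q+\dots+g_rX^{q^r},\qquad g_r\neq0 .
$$

\begin{prop}\label{criterion}
Let $v$ be a place of $K$ above a prime $\p$ of $A$ whose degree is prime to $r$. Assume that
$$
\frac{v(g_i)}{q^i-1}>\frac{v(g_r)}{q^r-1}\qquad\text{for } 1\leq i<r .
$$
Then $\phi$ satisfies the hypothesis of Theorem B.
\end{prop}
\begin{proof}
After a finite extension and an isomorphism, $g_r$ is a unit and the other $g_i$ have positive valuation. The reduction of $\phi_T$ is then $\F_{q^r}$-linear. Over $\overline k_v$ it defines a Drinfeld $\F_{q^r}[T]$-module of rank one. The ideal $\p$ remains prime in $\F_{q^r}[T]$, so it is the characteristic of this module. A module of rank one has no nonzero point killed by its characteristic.
\end{proof}

For $r=2$ the condition says that the invariant $j=g_1^{q+1}/g_2$ vanishes at a place above a prime of odd degree. This holds, for instance, whenever $j\in\F_q[T]$ has odd degree.

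\begin{coro}\label{density}
Consider the rank two modules over $K=\F_q(T)$ for which $g_1$ and $g_2\neq0$ are polynomials of degree less than $n$. As $n\to\infty$, a proportion tending to $1$ of them have the following property: for every $\varepsilon>0$ there is $c(\phi,\varepsilon)>0$ such that
$$
\hh(\a)\geq c(\phi,\varepsilon)\,[K(\a):K]^{-1-\varepsilon}
$$
for all non-torsion $\a\in\Kb$.
\end{coro}
\begin{proof}
By Proposition \ref{criterion} and Theorem B, it is enough that some prime of odd degree divides $g_1$ but not $g_2$. Let $\Sigma$ be a finite set of primes of odd degree. By the Chinese remainder theorem, the proportion of pairs for which no $\p\in\Sigma$ does so tends to
$$
\prod_{\p\in\Sigma}\big(1-q^{-\deg\p}+q^{-2\deg\p}\big).
$$
This product is arbitrarily small for suitable $\Sigma$, because the sum of $q^{-\deg\p}$ over the primes of odd degree diverges.
\end{proof}

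\appendix

\section{Averages of the Green function}

We keep the notation of Sections 1 and 3, and fix a place $u$ and a valuation $w|u$. The first proposition is a case of the main theorem of \cite{Baker}. We include the short proof.

\begin{prop}\label{baker}
There is a constant $C'_u$, depending only on $f$ and $u$, such that $G_w(Y)\geq -C'_uN\log 2N$ for every set $Y\subset\Kb$ with $N\geq 1$ elements.
\end{prop}
\begin{proof}
Write an integer $0\leq n<N$ in base $Q$ as $n=\sum_in_iQ^i$. Put
$$
s(n)=\sum_in_i,\qquad B_n(X)=\prod_i f^i(X)^{n_i}.
$$
The polynomial $B_n$ has degree $n$. The leading coefficient of $f^i$ has valuation $(Q^i-1)\kappa_u$, so that of $B_n$ has valuation $(n-s(n))\kappa_u$. Let $\Delta$ be the determinant of the matrix $(B_n(x))_{n<N,\,x\in Y}$. By Vandermonde's formula,
$$
2w(\Delta)=\sum_{x\neq y}w(x-y)+N(N-1)\kappa_u-2\kappa_u\sum_{n<N}s(n).
$$

On the other hand $w(f^i(x))\geq -Q^i\l_w(x)-C_u$, and so $w(B_n(x))\geq-(N-1)\l_w(x)-C_us(n)$. Hence
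$$
w(\Delta)\geq-(N-1)\sum_{x\in Y}\l_w(x)-C_u\sum_{n<N}s(n).
$$
Together these give $G_w(Y)\geq-2(C_u+|\kappa_u|)\sum_{n<N}s(n)$. Finally $s(n)\leq (Q-1)(1+\log_QN)$.
\end{proof}

The logarithm disappears when $\l_w$ vanishes on a disc. The proof replaces each point by a disc, as in the regularization of energies used by Favre and Rivera-Letelier \cite{FRL}.

\begin{prop}\label{bakerbis}
Assume that $f'(0)=0$. There is a constant $C''_u$, depending only on $f$ and $u$, such that for every set $Y\subset\Kb$ with $N\geq1$ elements,
$$
G_w(Y)\geq -C''_uN-2\sum_{x\in Y}\l_w(x).
$$
\end{prop}
\begin{proof}
Every monomial of $f$ has degree at least $2$. So there is an integer $\rho$, depending only on $f$ and $u$, such that $f$ maps the disc $\{w\geq\rho\}$ into itself. Since $f$ is additive, $\l_w$ is invariant under translation by this disc.

Let $\varpi\in K$ be a uniformizer at $u$, and let $J\geq2$. Replace each $x\in Y$ by the $J$ points $x_i=x+\zeta_{x,i}\,\varpi^\rho$, with $\zeta_{x,i}\in\overline\F_p$. As $\overline\F_p$ is infinite, we can choose these constants one after the other so that
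$$
w(x_i-y_{i'})=\min(w(x-y),\rho)\qquad\text{whenever }(x,i)\neq(y,i').
$$
The resulting set $Y'$ has $JN$ elements, and
$$
G_w(Y')\leq J^2G_w(Y)+J(J-1)\sum_{x\in Y}\big(\rho+\kappa_u+2\l_w(x)\big).
$$
By Proposition \ref{baker} the left-hand side is at least $-C'_uJN\log 2JN$. Dividing by $J^2$ and letting $J\to\infty$ gives the result, with $C''_u=|\rho+\kappa_u|$.
\end{proof}

\end{document}
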